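\documentclass[a4paper,11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=23mm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\diam}{diam}

\title{Constrained and canonical Ramsey numbers of trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The constrained Ramsey number $f(S,T)$ is the least $N$ for which every edge-coloring of $K_N$, with any number of colors, has a monochromatic copy of $S$ or a rainbow copy of $T$. Jamison, Jiang, and Ling conjectured that $f(S,T)=O(st)$ for all trees $S$ and $T$ on $s$ and $t$ vertices, which is best possible. We prove this conjecture. It was open even when $T$ is a path, where the best bound, due to Gishboliner, Milojevi\'c, Sudakov, and Wigderson, had an extra factor of inverse Ackermann type.

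As an application, we determine the Erd\H os--Rado number of every tree up to an absolute constant factor.
\end{abstract}

\section{Introduction}

When the number of colors is unrestricted, an edge-coloring of a large complete graph need not have two edges of the same color, and Ramsey's theorem says nothing about it. The canonical Ramsey theorem of Erd\H os and Rado \cite{ER} identifies the patterns that remain unavoidable. An edge-colored copy of a graph $H$ is called
\begin{itemize}
\item \emph{monochromatic} if it uses only one color,
\item \emph{rainbow} if it uses no color twice, and
\item \emph{lexicographic} if its vertices can be ordered so that two edges have the same color exactly when they have the same earlier endpoint.
\end{itemize}
The theorem implies that for large $N$, every edge-coloring of $K_N$ has a copy of $H$ of one of these three kinds. The \emph{Erd\H os--Rado number} $ER(H)$ is the first $N$ for which this happens. For estimates on these numbers and their variants, see \cite{DM,GMSW,GHMS,LR}.

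For trees the third pattern can be dispensed with, because a lexicographic $K_t$ contains a rainbow copy of each $t$-vertex tree. This leads to the \emph{constrained Ramsey number} $f(S,T)$ of two trees, the least $N$ for which every edge-coloring of $K_N$ has a monochromatic $S$ or a rainbow $T$. Let $S$ and $T$ have $s$ and $t$ vertices. Jamison, Jiang, and Ling \cite{JJL} proved that $f(S,T)=O(st\diam(T))$, which is $O(st^2)$ in the worst case, and conjectured that $f(S,T)=O(st)$.

They also showed that this would be best possible. One way to see this is the following standard construction, which we call the \emph{$(q,m)$-coloring}. Take disjoint sets $V_a$ of size $m$, indexed by $a\in\mathbb Z_q$, and give color $a+b$ to each edge between $V_a$ and $V_b$, allowing $a=b$. There are $qm$ vertices and at most $q$ colors, and each monochromatic component has at most $2m$ vertices. Hence $f(S,T)>(t-2)\lfloor (s-1)/2\rfloor$ whenever $s,t\ge3$.

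Most work on the conjecture has concerned the $t$-vertex path $P_t$, for which the diameter bound is weakest. Wagner \cite{W} proved that $f(S,P_t)=O(s^2t)$, and Loh and Sudakov \cite{LS} proved that $f(S,P_t)=O(st\log t)$. Gishboliner, Milojevi\'c, Sudakov, and Wigderson \cite{GMSW} then obtained $f(S,P_t)=O_k(st\,\alpha_k(t))$ for every fixed $k$, where $\alpha_k$ is the $k$th function in the inverse Ackermann hierarchy. Less is known for other trees $T$. When $S$ is a fixed star, an asymptotically sharp bound follows from work of Montgomery, Pokrovskiy, and Sudakov \cite{MPS}. If $T$ is only required to be properly colored, Pikhurko and Sudakov \cite[Appendix]{LS} showed that $O(st+t^2)$ vertices suffice. For arbitrary pairs of trees, we know of no improvement on the bound in \cite{JJL}. Our main result proves the conjecture in full.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that $f(S,T)\le Cst$ for every tree $S$ on $s$ vertices and every tree $T$ on $t$ vertices. Consequently, $f(S,T)=\Theta(st)$ whenever $s,t\ge 3$.
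\end{theorem}

The proof gives $C=2\cdot10^5$ in general and $C=180$ when $T$ is a path. We have not optimized these values, and the best constant remains unknown.

It was deduced in \cite{GMSW} that $ER(P_t)=O_k(t^2\alpha_k(t))$. Theorem~\ref{thm:main} gives $ER(T)=O(t^2)$ for every $t$-vertex tree. This is the right order for paths, but not for all trees. Our second result finds the right order in every case.

\begin{theorem}\label{thm:ER}
Let $T$ be a tree on $t\ge3$ vertices, and let $d_1\ge\dots\ge d_k$ be the degrees of its non-leaf vertices. Then, with absolute implied constants,
\[
ER(T)=\Theta\Big(tk+\max_{1\le i\le k} i\,d_i^2\Big).
\]
\end{theorem}

For example, $ER(T)=\Theta(t^2)$ for stars and for trees of bounded degree, including paths. On the other hand, $ER(T)=\Theta(t^{3/2})$ if all non-leaf vertices have degree $\Theta(\sqrt t)$.

We prove Theorem~\ref{thm:main} in Section~\ref{sec:constrained} and Theorem~\ref{thm:ER} in Section~\ref{sec:ER}. As in \cite{W,LS,GMSW}, the first proof passes to a set of vertices in which each vertex has a color of its own, and each edge, apart from certain ``rogue'' edges, takes the color of one of its endpoints. There are two main new ingredients. The first is a greedy choice of paths, which handles all scales at once and settles the case $T=P_t$. The second is a height function on a median ordering, which lets us embed a general tree layer by layer, at a cost proportional to the size of each layer. The suggestion that median orderings could help with general trees was made in \cite{LS}.

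\section{Constrained Ramsey numbers of pairs of trees}\label{sec:constrained}

We write $\chi(e)$ for the color of an edge $e$. The length of a path is its number of edges. For a positive integer $s$, call an edge-coloring of $K_N$ \emph{$s$-sparse} if the edges can be oriented so that at most $s$ edges of any one color leave any one vertex. We always fix such a \emph{reference orientation}, and in- and out-neighbors refer to it unless we say otherwise. The restriction of an $s$-sparse coloring to a vertex set $X$ is $s$-sparse, and any $k$ colors span at most $ks|X|$ edges in $X$. We will prove the following two statements.

\begin{theorem}\label{thm:path}
If $N\ge180st$, then every $s$-sparse coloring of $K_N$ contains a rainbow $P_t$.
\end{theorem}

\begin{theorem}\label{thm:sparse}
Let $C=2\cdot10^5$. If $N\ge Cst$, then every $s$-sparse coloring of $K_N$ contains a rainbow copy of every forest on at most $t$ vertices.
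\end{theorem}

A graph of minimum degree at least $s-1$ contains every $s$-vertex tree. So if a coloring has no monochromatic $S$, then for each color the vertices can be ordered so that each sends fewer than $s$ edges of that color forward. Orienting these edges forward shows that the coloring is $s$-sparse. Thus Theorem~\ref{thm:sparse} implies Theorem~\ref{thm:main}.

\subsection{Basic lemmas}

Fix $s$, $t$, and an $s$-sparse coloring of $K_N$. We first record when a leaf can be added greedily.

\begin{lemma}\label{lem:leaf}
Let $x$ be a vertex of a rainbow forest with fewer than $t$ vertices. Among any $2st$ out-neighbors of $x$, there is one that can be attached to $x$ as a new leaf so that the forest stays rainbow.
\end{lemma}
\begin{proof}
Fewer than $t$ of these out-neighbors lie in the forest, and fewer than $st$ are joined to $x$ in a color of the forest.
\end{proof}

When the greedy approach fails, we will find one of the following two structures.

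\begin{definition}
A vertex set $B$ is \emph{linked} if the following holds for all distinct $x,y\in B$ and every even $L\ge4$. For every set $W$ of vertices and every set $Q$ of colors with $|W|,|Q|\le t-L$, there is a rainbow path of length $L$ from $x$ to $y$ in $K_N$ with no interior vertex in $W$ and no color in $Q$.
\end{definition}

\begin{definition}
Let $Z$ and $U$ be disjoint vertex sets, and let $c$ assign to each $u\in U$ a color $c(u)$, called its \emph{label}. We say that $z\in Z$ and $u\in U$ \emph{agree} if $\chi(zu)=c(u)$. The triple $(Z,U,c)$ is a \emph{frame} if
\begin{itemize}
\item each color is the label of at most $s$ vertices, and
\item each $z\in Z$ agrees with all but at most $5st$ vertices of $U$.
\end{itemize}
\end{definition}

A frame remains a frame when vertices are deleted from $U$. By double counting, for every nonempty $Z'\subseteq Z$ and every $r\ge1$,
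\begin{equation}\label{eq:clean}
\text{at most $5rst$ vertices of $U$ disagree with more than $|Z'|/r$ vertices of $Z'$.}
\end{equation}

Frames are a variant of the structure that Loh and Sudakov \cite{LS} obtain from a maximal rainbow path. We cannot assume that long rainbow paths are absent, so we find them in a different way.

\begin{lemma}\label{lem:structure}
Let $n\ge st$ be an integer and let $N\ge6n$. Then at least one of the following holds.
\begin{enumerate}[label=(\alph*)]
\item Every $t$-vertex tree has a rainbow copy.
\item There is a linked set of size at least $n$.
\item There is a frame $(Z,U,c)$ with $|Z|\ge n$ and $|U|\ge n-st$.
\end{enumerate}
\end{lemma}
\begin{proof}
If some nonempty vertex set induces minimum out-degree at least $2st$, then (a) follows from Lemma~\ref{lem:leaf}. Otherwise, we can order the vertices so that each has fewer than $2st$ out-neighbors after it. Let $A$ consist of the first $n$ vertices. Fewer than $2stn$ edges are directed out of $A$, so fewer than $2n$ vertices outside $A$ have $st$ or more in-neighbors in $A$. Hence there is a set $B$ of $3n$ vertices outside $A$, each with fewer than $st$ in-neighbors in $A$.

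Call $x,y\in B$ \emph{far} if $\chi(xv)\ne\chi(yv)$ for at least $5st$ vertices $v\in A$, and \emph{close} otherwise. In particular, each vertex is close to itself. Suppose that some $x\in B$ is close to at least $n$ vertices of $B$. Let $Z$ be the set of these vertices, let $U$ be the set of out-neighbors of $x$ in $A$, and put $c(u)=\chi(xu)$. This is a frame as in (c).

We may therefore assume that for any two vertices of $B$, more than $n\ge t$ vertices of $B$ are far from both. We show that $B$ is linked. Given $x,y,L,W,Q$, put $x_0=x$ and $x_{L/2}=y$. For $i=1,\dots,L/2-1$, choose $x_i\in B\setminus(W\cup\{x_0,\dots,x_{i-1}\})$ far from both $x_{i-1}$ and $y$. Then $x_0,\dots,x_{L/2}$ are distinct, and consecutive ones are far.

For $i=1,\dots,L/2$ in turn, we insert a vertex $v\in A$ between $x_{i-1}$ and $x_i$. At least $5st$ choices satisfy $\chi(x_{i-1}v)\ne\chi(x_iv)$. Counting $W$, $Q$, and the earlier insertions, we must avoid at most $t$ vertices and at most $t$ colors. A vertex of $B$ has fewer than $2st$ edges to $A$ in these colors, namely fewer than $st$ incoming ones and at most $st$ outgoing ones. So fewer than $4st+t\le5st$ choices are excluded, and the path can be completed.
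\end{proof}

\subsection{Rainbow collections and long paths}

Fix a frame $(Z,U,c)$, and consider $u,v\in U$ with $c(u)\ne c(v)$. If $\chi(uv)=c(v)$, we call $u\to v$ a \emph{plain arc}; its direction need not match the reference orientation. If $\chi(uv)\notin\{c(u),c(v)\}$, we call $uv$ a \emph{rogue edge}, and its \emph{palette} is the three-element set $\{c(u),c(v),\chi(uv)\}$. A \emph{rogue matching} is a set of rogue edges with pairwise disjoint palettes, and its palette is the union of theirs. The edges of a rogue matching are vertex-disjoint.

\begin{definition}
A \emph{plain path} is a directed path of plain arcs, possibly a single vertex, whose vertices have distinct labels. A \emph{hook} consists of a plain path, called its \emph{stem}, followed by a rogue edge from the last vertex of the stem to a vertex whose label does not occur on the stem. A \emph{rainbow collection} is a family of vertex-disjoint paths, consisting of hooks and at most one plain path, such that the labels of all its vertices and the colors of all its rogue edges are pairwise distinct.
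\end{definition}

The next lemma is the linking argument of \cite{LS}. The term ``rainbow collection'' is from \cite{GMSW}.

\begin{lemma}\label{lem:glue}
Suppose that for any two vertices of $U$, at least $t$ vertices of $Z$ agree with both. If some rainbow collection has at least $t$ vertices, then there is a rainbow $P_t$.
\end{lemma}
\begin{proof}
We may assume that the collection has at most $t$ members. List them with the plain path, if there is one, last. Join the last vertex of each member to the first vertex of the next through a new vertex of $Z$ that agrees with both. Apart from the rogue edges, each edge of the resulting path has the label of one of its endpoints as its color. The last vertex of a hook supplies the color of the edge after it, and every other vertex of the collection supplies the color of the edge before it. So no label is used twice, and the path is rainbow.
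\end{proof}

To build a large collection, we repeatedly take a longest hook with a new rogue color. The point is that the length of the $k$th hook bounds the number of leftover vertices whose last rogue color was chosen between steps $k$ and $2k$.

\begin{proof}[Proof of Theorem~\ref{thm:path}]
Some vertex has out-degree greater than $s$, which settles the case $t\le3$. Let $t\ge4$, suppose that there is no rainbow $P_t$, and apply Lemma~\ref{lem:structure} with $n=30st$. A linked set would give a rainbow path of even length $L\in\{t-1,t\}$. So we obtain a frame with $|Z|\ge30st$ and $|U|\ge29st$.

Delete from $U$ the vertices that disagree with more than a third of $Z$. By \eqref{eq:clean}, at least $14st$ vertices remain. Lemma~\ref{lem:glue} now applies, so every rainbow collection has fewer than $t$ vertices. A rogue matching is a rainbow collection, so the palette $Q$ of a maximal rogue matching has size less than $3t/2$. Delete from $U$ the vertices with labels in $Q$, leaving $|U|>12st$. By maximality, every remaining rogue edge has its color in $Q$. In particular, this color is not the label of a remaining vertex.

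Let $H_0$ be a longest plain path, and let $p_0$ be its number of vertices. Given $H_0,\dots,H_{i-1}$, let $H_i$ be a longest hook that shares no label with them and whose rogue edge differs in color from all of their rogue edges. Let $\gamma_i$ be the color of this edge, and let $p_i$ be the number of vertices of the stem of $H_i$. Stop when there is no such hook, say after $H_m$. Then $p_1\ge\dots\ge p_m$, and $H_0,\dots,H_m$ form a rainbow collection. Hence $p_0+\dots+p_m<t$, and the set $X$ of vertices of $U$ whose labels do not occur in the collection satisfies $|X|>11st$.

Each rogue edge inside $X$ has one of the colors $\gamma_1,\dots,\gamma_m$, as otherwise it could serve as $H_{m+1}$. For $u\in X$, let $\rho(u)$ be the largest $i$ such that $u$ lies on a rogue edge of color $\gamma_i$ inside $X$, and fix such an edge $uw(u)$. If $u$ lies on no rogue edge inside $X$, put $\rho(u)=0$. Partition $X$ into the sets
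\[
Y_0=\{u:\rho(u)=0\}\qquad\text{and}\qquad Y_k=\{u:k\le\rho(u)<2k\},
\]
where $k$ runs over the powers of two $1,2,4,\dots$ that are at most $m$.

\begin{claim}
We have $|Y_0|\le sp_0$, and $|Y_k|\le5skp_k$ for each such $k$.
\end{claim}
\begin{proof}
Take one vertex of $Y_0$ with each label that occurs there. The plain arcs form a tournament on these vertices. Every tournament has a directed Hamiltonian path, so $p_0\ge|Y_0|/s$.

Now let $k\ge1$ and $Y_k\ne\varnothing$. Define a graph on $Y_k$ by joining distinct $u$ and $v$ if $uv$ is rogue, if $c(u)=c(v)$, or if $c(v)=c(w(u))$ or $c(u)=c(w(v))$. The rogue edges inside $Y_k$ use at most $2k-1$ colors, so the number of edges of this graph is at most
\[
\Big((2k-1)s+\frac{s-1}{2}+s\Big)|Y_k|.
\]
Its average degree is therefore at most $5ks-1$. By Tur\'an's theorem, it has an independent set $I$ with $|I|\ge|Y_k|/(5ks)$.

The plain arcs form a tournament on $I$. Take a directed Hamiltonian path in it, ending at $u$ say, and append the edge $uw(u)$. No vertex of $I$ has label $c(w(u))$, so this is a hook. It lies in $X$, and its rogue color $\gamma_{\rho(u)}$ is not among $\gamma_1,\dots,\gamma_{k-1}$. It was thus a candidate for $H_k$, which gives $|I|\le p_k$.
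\end{proof}

By monotonicity, $kp_k\le2\sum_{k/2<i\le k}p_i$. Summing over $k$, we get
\[
|X|\le sp_0+10s(p_1+\dots+p_m)<10st,
\]
a contradiction.
\end{proof}

\subsection{Heights in a median ordering}

A \emph{median ordering} of a tournament is an ordering $v_1,\dots,v_n$ of its vertices with as many forward arcs as possible. For $i<j$, at least half of $v_{i+1},\dots,v_j$ are out-neighbors of $v_i$ in the tournament, since otherwise moving $v_i$ to just after $v_j$ would gain forward arcs. Havet and Thomass\'e \cite{HT} used this property to embed trees in tournaments, and it is also central to \cite{LS,GMSW}.

We need a form of it that tolerates a growing set $F$ of forbidden vertices. Define the \emph{height} of $v_i$ with respect to $F$ by
\[
h_F(v_i)=|\{j>i:v_j\notin F\}|-|\{j>i:v_j\in F\}|.
\]
This is defined whether or not $v_i\in F$.

\begin{lemma}\label{lem:height}
Heights have the following properties.
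\begin{enumerate}[label=(\roman*)]
\item If $F\subseteq F'$, then $h_F(v)-2|F'\setminus F|\le h_{F'}(v)\le h_F(v)$ for every vertex $v$.
\item For every integer $m\ge0$, at most $m+2|F|$ vertices $v$ have $h_F(v)<m$.
\item If $d$ is a positive integer and $h_F(u)\ge2d$, then in the tournament $u$ has at least $d$ out-neighbors $v\notin F$ with $h_F(v)\ge h_F(u)-2d$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) is immediate, and (ii) follows from $h_F(v_i)\ge n-i-2|F|$. For (iii), let $u=v_i$. The heights of consecutive vertices differ by exactly one, and $h_F(v_n)=0$. So there is a first $j>i$ with $h_F(v_j)=h_F(u)-2d$, and all of $v_{i+1},\dots,v_j$ have at least this height. If $b$ of them are in $F$, then exactly $b+2d$ are not. Hence at least $b+d$ of them are out-neighbors of $u$, and at least $d$ of those lie outside $F$.
\end{proof}

\subsection{Cores and threads}

A \emph{tip} of a rooted tree is a vertex with no children. It is a standard fact that a tree with few leaves consists mostly of long bare paths (see, e.g., \cite{K}). We use the following version.

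\begin{lemma}\label{lem:threads}
Let $T$ be a rooted tree with at most $t$ vertices and with $\ell$ tips. For some $m<3\ell$, there are $m$ paths in $T$, called \emph{threads}, such that
\begin{itemize}
\item each thread has length at least $6$ and at most $\lceil t/\ell\rceil$,
\item each interior vertex of a thread has degree two in $T$ and lies on no other thread, and
\item deleting the interior vertices of all threads leaves a forest, called the \emph{core}, with at most $15\ell-m$ vertices.
\end{itemize}
\end{lemma}
\begin{proof}
Mark the root, the tips, and the at most $\ell-1$ vertices with two or more children. The paths from the marked non-root vertices to their nearest marked ancestors partition $E(T)$. By marking at most $t/\lceil t/\ell\rceil\le\ell$ further vertices, we can ensure that all these paths have length at most $\lceil t/\ell\rceil$. There are now at most $3\ell$ marked vertices and fewer than $3\ell$ paths. Let the threads be the paths of length at least $6$. Each other path has at most four interior vertices, so the core has at most $3\ell+4(3\ell-m)\le15\ell-m$ vertices.
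\end{proof}

\subsection{Main embedding}

We now embed a tree using a frame, assuming that forests of the size of its core can be embedded in any moderately large set. That assumption will later come from induction.

\begin{proposition}\label{prop:embed}
Let $T$ be a rooted tree with $t$ vertices and $\ell_1$ tips. Consider an $s$-sparse coloring with a frame $(Z,U,c)$, where $|Z|\ge27000st$ and $|U|\ge2000st$. Suppose that every set of $60st$ vertices contains a rainbow copy of every forest on at most $15\ell_1$ vertices. Then there is a rainbow copy of $T$.
\end{proposition}

The idea is to strip layers of tips from $T$, reserving a range of $O(s\ell)$ heights in $U$ for a layer of size $\ell$. This range is enough as long as the unreserved part of $U$ has no rogue matching much larger than $\ell$. Once it has such a matching, we stop. The remaining tree then has only $O(\ell)$ threads. We cut them out of one long rainbow path in $Z$, and use the matching to attach them to the core.

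\begin{proof}
By Theorem~\ref{thm:path}, there is a rainbow path $P$ on $150t$ vertices inside $Z$. Delete from $U$ every vertex whose label is a color of $P$, every vertex that disagrees with more than $|Z|/32$ vertices of $Z$, and every vertex that disagrees with more than $|V(P)|/32$ vertices of $P$. By \eqref{eq:clean}, we delete at most $(150+160+160)st$ vertices, so now $|U|\ge1500st$.

Define a tournament $\vec U$ on $U$ by taking all plain arcs and giving every other edge its reference orientation. Thus
\begin{equation}\label{eq:rogue}
\text{in $\vec U$, at most $s$ rogue edges of any one color leave any one vertex.}
\end{equation}
All heights below refer to one fixed median ordering of $\vec U$.

Let $T_1=T$, and obtain $T_{j+1}$ by deleting all tips of $T_j$, until we reach a tree $T_r$ consisting of the root alone. Let $\ell_j$ be the number of tips of $T_j$. Every tip of $T_{j+1}$ has a child that is a tip of $T_j$, so $\ell_1\ge\dots\ge\ell_r$. Also $\ell_1+\dots+\ell_r=t$. Put
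\[
m_j=320s(\ell_1+\dots+\ell_{j-1}).
\]

\paragraph{Step 1: Choosing where to stop.}
Start with $F_1=\varnothing$. Given $F_j\subseteq U$, let
\[
X_j=\{u\in U\setminus F_j:h_{F_j}(u)\ge m_j\}.
\]
If $j=r$, or if $X_j$ contains a rogue matching with $42\ell_j$ edges, set $J=j$ and stop. Otherwise, let $Q_j$ be the palette of a maximal rogue matching in $X_j$, and put $F_{j+1}=F_j\cup c^{-1}(Q_j)$.

For $j<J$ we have $|Q_j|<126\ell_j$, and hence $|F_J|\le126st$. Moreover, for $j<J$ no vertex of $U\setminus F_J$ has its label in $Q_j$. So by maximality,
\begin{equation}\label{eq:few}
\text{for $j<J$, every rogue edge inside $X_j\setminus F_J$ has its color in $Q_j$.}
\end{equation}

\paragraph{Step 2: Embedding $T_J$.}
Call an embedding of a tree \emph{tidy} if it is rainbow, its image lies in $Z\cup(U\setminus F_J)$, and the label of each of its vertices in $U$ is the color of one of its edges.

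\begin{claim}\label{claim:top}
There is a tidy embedding of $T_J$ into $Z\cup X_J$ such that at most $33\ell_J$ of its colors are labels of vertices of $U$.
\end{claim}
\begin{proof}
If $J=r$, map the root to any vertex of $Z$. Otherwise, write $\ell=\ell_J$, and let $M$ be a rogue matching in $X_J$ with $42\ell$ edges. Call $z\in Z$ \emph{good} if it agrees with both endpoints of at least three quarters of the edges of $M$. For each edge of $M$, at most $|Z|/16$ vertices of $Z$ disagree with one of its endpoints. By double counting, at most a quarter of the vertices of $Z$ are not good. In the same way, at most a quarter of the vertices of $P$ are not good.

Apply Lemma~\ref{lem:threads} to $T_J$. There are at least $\frac34|Z|-150t\ge60st$ good vertices outside $P$. Since $\ell\le\ell_1$, we can place a rainbow copy of the core on these vertices.

Next, we go through the threads one at a time. For a thread of length $L$, we choose a subpath of $P$ on $a=L-5$ vertices, where $1\le a\le t/\ell$. We require that its ends are good, that it has no color of the core or of an edge of $M$, and that it is vertex-disjoint from the subpaths chosen earlier. There are more than $149t$ subpaths on $a$ vertices. Of these,
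\begin{itemize}
\item at most $2\cdot150t/4=75t$ have an end that is not good;
\item at most $(15\ell+42\ell)a\le57t$ contain an excluded color, because $P$ is rainbow;
\item at most $t+3\ell a\le4t$ meet an earlier subpath, because an earlier subpath on $a'$ vertices meets fewer than $a'+a$ of them.
\end{itemize}
As $75+57+4<149$, a suitable subpath exists.

To complete a thread with ends $x$ and $y$, we join the image of $x$ to the first vertex of its subpath, and the image of $y$ to the last vertex, each by a path of length three. The total length is then $(a-1)+6=L$. So we have to join fewer than $6\ell$ pairs $z,z'$ of good vertices, and we do so one pair at a time. At least $21\ell$ edges of $M$ have both endpoints agreeing with both $z$ and $z'$. Fewer than $15\ell$ of them have a color of the core in their palette, and fewer than $6\ell$ were used for earlier pairs. Take any other such edge $uv$ and use the path $zuvz'$. Its three colors form the palette of $uv$.

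These palettes are pairwise disjoint and avoid the colors of the core. They also avoid the colors of the chosen subpaths, since no label is a color of $P$ and the subpaths have no color of an edge of $M$. So the embedding is rainbow, and it is tidy by construction. A color of the embedding that is a label must lie on the core or on a joining path, so there are at most $15\ell+3\cdot6\ell=33\ell$ such colors.
\end{proof}

\paragraph{Step 3: Restoring the layers.}
For a tidy embedding $\phi$, let $F(\phi)$ consist of $F_J$ together with all vertices of $U$ whose label is a color used by $\phi$. By tidiness, $F(\phi)$ contains every vertex of $U$ in the image of $\phi$. The case $j=1$ of the next claim proves the proposition.

\begin{claim}
For each $j=J,J-1,\dots,1$, there is a tidy embedding $\phi$ of $T_j$ such that every $u\in U$ in its image satisfies $h_{F(\phi)}(u)\ge m_j-66s\ell_j$.
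\end{claim}
\begin{proof}
For $j=J$, take the embedding from Claim~\ref{claim:top}. It has $|F(\phi)\setminus F_J|\le33s\ell_J$, so the bound follows from the definition of $X_J$ and Lemma~\ref{lem:height}(i).

Now let $j<J$, and suppose that we have such an embedding of $T_{j+1}$. Call its vertices in $U$ \emph{old}. We add the $\ell_j$ tips of $T_j$ one at a time, mapping them to \emph{new} vertices of $U$ and keeping the embedding tidy. Write $F=F(\phi)$ for the current embedding $\phi$. When $i$ tips remain to be added, we maintain
\begin{equation}\label{eq:invariant}
h_F(u)\ge m_j+252s\ell_j+2si\ \text{ for old $u$},\qquad
h_F(u)\ge m_j+2si\ \text{ for new $u$}.
\end{equation}
This holds for $i=\ell_j$, since $m_{j+1}-66s\ell_{j+1}\ge m_j+254s\ell_j$. For $i=0$ it implies the claim.

Let $i\ge1$, and let $x$ be the image of the parent of the next tip. It suffices to find a vertex $v$ with
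\begin{equation}\label{eq:want}
v\in U\setminus F,\qquad \chi(xv)=c(v),\qquad h_F(v)\ge m_j+2si.
\end{equation}
Indeed, since $v\notin F$, neither the vertex $v$ nor the color $c(v)$ has been used, and mapping the tip to $v$ keeps the embedding tidy. The set $F$ gains at most $s$ vertices, so each height drops by at most $2s$, and \eqref{eq:invariant} holds with $i-1$ in place of $i$.

Suppose first that $x\in Z$. We have $|F|\le|F_J|+st\le127st$ and $m_j+2si\le320st$. By Lemma~\ref{lem:height}(ii), at most $574st$ vertices fail the height condition in \eqref{eq:want}. At most $127st$ vertices lie in $F$, and at most $5st$ disagree with $x$. Since $|U|>706st$, a suitable $v$ exists.

Otherwise, $x$ is old. Put $d=126s\ell_j$. By \eqref{eq:invariant} and Lemma~\ref{lem:height}(iii), $x$ has at least $d$ out-neighbors $v\notin F$ in $\vec U$ with $h_F(v)\ge m_j+2si$. Since $F_j\subseteq F_J\subseteq F$, Lemma~\ref{lem:height}(i) shows that they all lie in $X_j\setminus F_J$. So does $x$, because $h_{F_j}(x)\ge h_F(x)\ge m_j$ and the embedding is tidy. By \eqref{eq:few} and \eqref{eq:rogue}, at most $s|Q_j|<d$ of the edges $xv$ are rogue. Choose one that is not. The color $c(x)$ has been used and $c(v)$ has not, so the two labels differ. Hence $x\to v$ is a plain arc, and \eqref{eq:want} holds.
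\end{proof}
This completes the proof of Proposition~\ref{prop:embed}.
\end{proof}

\subsection{Endgame}

It remains to run the induction. Trees with many tips are handled by deleting the tips, much as in \cite[Appendix]{LS}. For the other trees, the induction hypothesis is applied to the core.

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
We use induction on $t$, the case $t=1$ being trivial. It is enough to embed each tree $T$ with exactly $t\ge2$ vertices. Root $T$ arbitrarily, and let $\ell_1$ be its number of tips, so that $1\le\ell_1<t$.

Suppose that $\ell_1\ge4t/C$. At most $4st$ vertices have out-degree less than $2st$, since any $4st+1$ vertices induce average out-degree $2st$. The other vertices number at least $Cst-4st\ge Cs(t-\ell_1)$. By induction, they contain a rainbow copy of $T$ with its tips deleted. Lemma~\ref{lem:leaf} then lets us add the tips one by one.

So assume that $\ell_1<4t/C$. Then $15\ell_1<t$ and $Cs\cdot15\ell_1<60st$. By induction, every set of $60st$ vertices contains a rainbow copy of every forest on at most $15\ell_1$ vertices. Apply Lemma~\ref{lem:structure} with $n=30000st$. In case (a) we are done, and in case (c) we are done by Proposition~\ref{prop:embed}.

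In case (b), let $B$ be the linked set, and apply Lemma~\ref{lem:threads} to $T$. Move the first edge of each thread of odd length into the core. The enlarged core has at most $15\ell_1$ vertices, so it has a rainbow copy in $B$. All threads now have even length at least $6$, and we add them one at a time. When a thread of length $L$ is to be added, at most $t-L$ colors are in use, and so are at most $t-L$ vertices other than its two ends. Since $B$ is linked, the thread can be embedded with new interior vertices and new, distinct colors. This yields a rainbow copy of $T$.
\end{proof}

\section{Erd\H os--Rado numbers of trees}\label{sec:ER}

Fix a tree $T$ on $t\ge3$ vertices. Let $w_1,\dots,w_k$ be its non-leaf vertices, with degrees $d_1\ge\dots\ge d_k$, and root $T$ at $w_1$. Put
\[
D=\max_{1\le i\le k}i\,d_i^2\qquad\text{and}\qquad\Lambda=tk+D.
\]
We must show that $ER(T)=\Theta(\Lambda)$.

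Every orientation of a tree is acyclic. Hence a copy of a tree is lexicographic if and only if each edge can be assigned to one of its endpoints, its \emph{owner}, so that two edges have the same color exactly when they have the same owner. In particular, a rainbow copy is lexicographic: let each non-root vertex own the edge to its parent.

\subsection{Lower bounds}

Both terms of $\Lambda$ come from the $(q,m)$-coloring defined in the introduction.

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:ER}]
Choose an edge from each $w_i$ to one of its children. No vertex lies on more than two of these $k$ edges, so a lexicographic copy of $T$ uses at least $k/2$ colors. For $k\ge3$, take $q=\lceil k/2\rceil-1$ and $m=\lfloor(t-1)/2\rfloor$. The $(q,m)$-coloring has no lexicographic or monochromatic copy of $T$, so $ER(T)>qm=\Omega(tk)$. For $k\le2$, the trivial bound $ER(T)\ge t$ gives the same conclusion.

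Now fix $i$ with $D=id_i^2$. If $d_i<4$, then $D\le9t\le 9\,ER(T)$. Otherwise, take $m=\lfloor d_i/4\rfloor$ and $q=im$. Since $2m<t$, the $(q,m)$-coloring has no monochromatic $T$. In a lexicographic copy, each of $w_1,\dots,w_i$ would own at most $2m-1$ edges, while having at least $4m-1$ children. So at least $2im>q$ vertices would own the edge to their parent, and these edges would have distinct colors. This is impossible, so $ER(T)>im^2=\Omega(D)$.
\end{proof}

\subsection{Upper bounds}

We will attach the leaves at each $w_i$ either all in one color or all in distinct colors. The next lemma takes care of the second option. Call a vertex \emph{$d$-rich} if it is incident to a set of $2\Lambda$ edges in which no color appears more than $d$ times.

\begin{lemma}\label{lem:rich}
Let $I\subseteq\{1,\dots,k\}$, and obtain $T'$ from $T$ by deleting the leaves adjacent to $w_i$ for all $i\in I$. Suppose that there is a lexicographic copy of $T'$ with at most $k$ colors, in which the image of $w_i$ is $d_i$-rich for every $i\in I$. Then there is a lexicographic copy of $T$.
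\end{lemma}
\begin{proof}
We add the missing leaves one at a time, in increasing order of $i$. Each new edge gets a new color and is owned by the leaf. Since $d_j\le\sqrt{D/j}$ for all $j$, we have
\[
d_1+\dots+d_i\le2\sqrt{Di}\le2D/d_i.
\]
So when a leaf is to be added at $w_i$, at most $k+2D/d_i$ colors are in use. Consider the $2\Lambda$ edges given by richness. At most $kd_i+2D$ of them have a used color, and fewer than $t$ lead to a used vertex. As $kd_i+2D+t\le2\Lambda$, one of them can be added.
\end{proof}

Call a vertex $x$ \emph{flexible} in a subgraph $G$ if, for every set $Q$ of at most $k$ colors, at least $3\Lambda$ edges of $G$ at $x$ have colors outside $Q$. Suppose that a partial embedding of $T$ uses at most $k$ colors and maps $w_i$ to such a vertex $x$. Then at least $2\Lambda$ edges of $G$ at $x$ are \emph{available}, meaning that they have an unused color and lead to an unused vertex. Consequently,
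\begin{equation}\label{eq:star}
\text{either $d_i$ available edges at $x$ have the same color, or $x$ is $d_i$-rich.}
\end{equation}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:ER}]
Let $N=(C+42)\Lambda$, with $C$ as in Theorem~\ref{thm:sparse}, and consider a coloring of $K_N$ with no monochromatic $T$. This coloring is $t$-sparse.

Suppose that at least $Ctk$ vertices are each incident to $2t$ or more colors. By Theorem~\ref{thm:sparse}, these vertices contain a rainbow copy of the subtree on $w_1,\dots,w_k$. We can extend it greedily to a rainbow $T$: among $2t$ edges of distinct colors at a vertex, fewer than $t$ have a used color and fewer than $t$ lead to a used vertex.

We may therefore fix a set $V$ of $n=42\Lambda$ vertices, each incident to fewer than $2t$ colors. In both cases below we construct a copy of a tree $T'$ as in Lemma~\ref{lem:rich}. Only $w_1,\dots,w_k$ will own edges, so at most $k$ colors are ever in use.

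\paragraph{Case 1:}
There is a nonempty $X\subseteq V$ such that every vertex of $X$ is flexible in the complete graph $G$ on $X$.

Map the root into $X$, and process the non-leaf vertices with parents before children. Suppose that $w_i$ has been mapped to $x$. If $d_i$ available edges at $x$ have the same color, embed all children of $w_i$ along such edges. Otherwise, $x$ is $d_i$-rich by \eqref{eq:star}. There are at least $2\Lambda\ge2tk$ available edges at $x$, in fewer than $2t$ colors, so $k$ of them have the same color. Embed the non-leaf children of $w_i$ along such edges, and omit its leaves. In either case $w_i$ owns the new edges. Lemma~\ref{lem:rich} then gives a lexicographic $T$.

\paragraph{Case 2:}
There is no such $X$.

By repeatedly removing a vertex that is not flexible, we obtain an ordering of $V$ and sets $Q(u)$ of at most $k$ colors, such that fewer than $3\Lambda$ edges from $u$ to later vertices have colors outside $Q(u)$. In the reference orientation, at most $tk\le\Lambda$ edges leaving $u$ have colors in $Q(u)$. Thus at least
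\[
\binom n2-4\Lambda n>16\Lambda n
\]
arcs $z\to u$ inside $V$ satisfy $\chi(zu)\in Q(u)$. By considering a random partition, we find $V=A\cup B$ such that more than $4\Lambda n$ of these arcs go from $A$ to $B$. Keep only those arcs, and apply the following two operations for as long as they remove anything:
\begin{itemize}
\item if $z\in A$ lies on fewer than $4\Lambda$ arcs, delete all of them;
\item if $u\in B$ lies on fewer than $t$ arcs of some color, delete all arcs of that color at $u$.
\end{itemize}
Each vertex is responsible for at most $4\Lambda$ deletions, since $|Q(u)|\le k$. So some arcs survive. Let $G$ be the graph they form, without isolated vertices. Each vertex of $G$ in $A$ is flexible in $G$, because any $k$ colors appear on at most $tk\le\Lambda$ arcs leaving it. At each vertex of $G$ in $B$, every color that appears does so at least $t$ times.

Map the root to a vertex of $G$ in $A$, and process the non-leaf vertices of even depth in order of depth. Suppose that $w_i$ has been mapped to $z\in A$. For each non-leaf child $w$ of $w_i$ in turn, choose an available edge $zu$ and map $w$ to $u$. Then map the children of $w$ to unused vertices joined to $u$ in $G$ in color $\chi(zu)$, which is possible because $u$ has at least $t$ neighbors in this color. Let $w$ own all edges incident to it. After this, if $d_i$ available edges at $z$ have the same color, embed the leaves adjacent to $w_i$ along such edges, with $w_i$ as their owner. Otherwise, $z$ is $d_i$-rich by \eqref{eq:star}, and we omit these leaves. Once again, Lemma~\ref{lem:rich} gives a lexicographic copy of $T$.
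\end{proof}

\end{document}
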